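\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bG}{\mathbf G}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wn}[2]{|\!|\!|#1|\!|\!|_{#2}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
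\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Random matrix statistics of phase shifts]{Random matrix statistics of phase shifts for semiclassical potentials with polynomial decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spacings between phase shifts, the eigenphases of the scattering matrix, for semiclassical Schr\"odinger operators on $\RR^d$, $d\ge3$. Gell-Redman and Hassell found the limiting density of phase shifts for potentials asymptotic to $v_0(\hat x)|x|^{-\alpha}$, $\alpha>d$. We add to any such potential a smooth, short range Gaussian potential which does not depend on $h$. We prove that the density is unchanged, and that the joint statistics of consecutive spacings converge to those of Dyson's circular orthogonal ensemble, with probability $1-O(h^\infty)$. No assumption is made on the classical dynamics.

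The proof shows that the tail of the potential turns every wave leaving the interaction region into a Gaussian random wave, and deduces universality from this without any information about the eigenvectors.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$ and $E>0$, let $V$ be a smooth, real, short range potential on $\RR^d$, and write $\Delta=-\sum\partial_i^2$. The operator
$$
H_h=h^2\Delta+V-E
$$
has a (relative) scattering matrix $S_h$, a unitary operator on $L^2(\Sph)$ which differs from the identity by a compact operator. Its eigenvalues are $e^{2i\delta_j}$, where the $\delta_j\in[0,\pi)$ are the phase shifts. We list those in $(0,\pi)$ in increasing order, with multiplicity.

Gell-Redman and Hassell \cite{GH} treated smooth real potentials $V_0$ such that, for some $\alpha>d$, some $c>0$ and all multi-indices $k$,
\begin{equation}\label{eq:V0}
\partial^k\big(V_0(x)-v_0(\hat x)|x|^{-\alpha}\big)=O(|x|^{-\alpha-c-|k|}),\qquad |x|\to\infty,\quad v_0\in C^\infty(\Sph).
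\end{equation}
With $\gamma=(d-1)/(\alpha-1)$, they proved that for each compact interval $I\subset(0,\pi)$
\begin{equation}\label{eq:GH}
\lim_{h\to0}h^{\alpha\gamma}\,\#\{j:\delta_j\in I\}=\mu(I).
\end{equation}
Here $\mu$ is the pushforward to $\RR/\pi\ZZ$ of a measure $c_\pm|\delta|^{-1-\gamma}d\delta$ on $\pm\delta>0$, and $c_\pm\ge0$ depend only on $E$ and on $V_0$ near infinity. Thus $\mu$ is either zero or has positive density everywhere.

The physical conjectures about phase shifts concern the much finer scale of their spacing. For scattering which is chaotic or disordered, and invariant under time reversal, the spacings are expected to follow the circular orthogonal ensemble (COE); see Bl\"umel and Smilansky \cite{BS} and \cite{DS,JP}. We prove this for the potentials
\begin{equation}\label{eq:model}
V=V_0+W,\qquad W(x)=\la x\ra^{-\beta}\,(\psi*\xi_0)\big(\la x\ra^{\alpha-1}x\big),\qquad \frac\alpha2<\beta<\frac{7\alpha}{12},
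\end{equation}
where $\xi_0$ is white noise on $\RR^d$ and $\psi\in C_c^\infty(\RR^d)$ is nonnegative and not identically zero. Almost surely $W$ is smooth and $O(|x|^{-\beta}\sqrt{\log|x|})$ at infinity. It is drawn once, and does not depend on $h$.

As in \cite{OH}, we measure spacings by the ratios $r_j=(\delta_{j+2}-\delta_{j+1})/(\delta_{j+1}-\delta_j)$, which need no normalization. For a bounded continuous function $O$ on $(0,\infty)^k$ let
$$
O_j=O(r_j,\dots,r_{j+k-1}),
$$
with $O_j=0$ if this is undefined. Let $\la O\ra$ be the mean of the same quantity for the limiting gap sequence of the COE. This is also the limiting gap sequence in the bulk of the Gaussian orthogonal ensemble (GOE) \cite{Me}.

\medskip
\noindent\textbf{Main Theorem:}
\textit{Let $d\ge3$, let $V_0$ satisfy \eqref{eq:V0}, and let $V$ be given by \eqref{eq:model}. For every compact interval $I\subset(0,\pi)$, every $O$ as above and every $e_0>0$, the phase shifts of $V$ satisfy
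$$
\PP\Big(\Big|h^{\alpha\gamma}\sum_{\delta_j\in I}O_j-\mu(I)\la O\ra\Big|>e_0\Big)=O(h^\infty),
$$
where $\mu$ is the measure associated with $V_0$ by \eqref{eq:GH}.}
\medskip

The probability of failure is small enough to give a statement about individual potentials.

\begin{corollary}\label{cor:as}
Suppose that $\mu\ne0$. For almost every $W$ there is a set $\mathcal B$ with $|\mathcal B\cap(0,h)|=O(h^\infty)$ such that, for all $I$ and $O$,
$$
\frac{\sum_{\delta_j\in I}O_j}{\#\{j:\delta_j\in I\}}\longrightarrow\la O\ra,\qquad h\to0,\quad h\notin\mathcal B.
$$
The empirical distribution of the normalized spacings $m(\delta_{j+1}-\delta_j)/(\delta_{j+m}-\delta_j)$, $\delta_j\in I$, tends to the Gaudin--Mehta law of the COE when $h\to0$ outside $\mathcal B$ and then $m\to\infty$.
\end{corollary}

Both statements are proved in Section \ref{sec:main}, from three propositions which are established in the later sections. The Main Theorem differs from \eqref{eq:GH} in the following respects.
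\begin{itemize}
\item It describes the spectrum on the scale $h^{\alpha\gamma}$ of a single spacing.
\item The two terms of \eqref{eq:model} have separate roles. The density comes from $V_0$ alone, and the spacing law comes from $W$ alone. For example, $V_0$ may be central, in which case its own phase shifts are highly degenerate. It may also be trapping.
\item The potential $W$ is not a symbol, so the description of $S_h$ as a Fourier integral operator, on which \cite{GH} rests, is not available.
\end{itemize}

The scaling in \eqref{eq:model} is explained as follows. A ray passing the origin at distance $h^{-1/(\alpha-1)}$ acquires a phase of order one from $V_0$. This effective radius is $R=h^{-\alpha/(\alpha-1)}$ wavelengths, and $N=R^{d-1}$ channels take part in the scattering. At that radius $W$ oscillates on the scale of a wavelength. It is too weak there to alter the density, but it diffracts waves through large angles.

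There are two obstacles to a comparison with random matrices. First, the relevant part of $S_h$ has $N^2=R^{2d-2}$ entries, while the potential supplies only about $R^d$ random variables. For $d\ge3$ there is therefore no GOE component of full size. Second, the scattering well inside the effective radius is strong, and we know nothing about the eigenvectors that it produces.

We overcome both by working slightly outside the effective radius, where there are many more channels than $N$. In Section \ref{sec:waves} we show that one scattering there makes \emph{all} the relevant waves Gaussian simultaneously, as in Dvoretzky's theorem. A second scattering then has a GOE component on every spectral window containing a small power of $N$ phase shifts. In Section \ref{sec:matrix} we show that this lower bound, with an averaged upper bound, implies universality. The eigenfunctions might still be very large at some points. We do not exclude this; instead we condition on the potential at such points, one scale at a time.

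The randomness is essential to this argument. We do not prove the Bl\"umel--Smilansky conjecture for a prescribed chaotic potential, and we do not expect the range of $\beta$ in \eqref{eq:model} to be optimal.

\medskip

Earlier results on the density of phase shifts include \cite{SY,DGHH,GHZ,In,GI}. On the scale of the spacing, Zelditch and Zworski \cite{ZZ} proved Poisson pair correlation for a family of integrable surfaces. We know of no earlier proof of random matrix spacings for the semiclassical scattering matrix of a potential on $\RR^d$, $d\geq3$. The closest results concern eigenvalues of sequences of random operators in finite volume. GOE statistics were obtained by Valk\'o and Vir\'ag \cite{VV} on long thin boxes, and recently for weak Anderson disorder on random regular graphs \cite{OA} and on discrete tori, by Yang and Yin \cite{YY}. The last proof passes through an entrywise local law, which we do not have. Moy \cite{Mo} found random matrix fluctuations for smoothed counting functions of randomly perturbed semiclassical operators.

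Several of our tools come from elsewhere. Reduction to a small GOE component is the method of Erd\H os, Schlein and Yau \cite{ESY}, and we use it through the theorems of \cite{LY,HL}. Entropy bounds for waves in random decaying potentials go back to Bourgain \cite{Bo}. Black, Drogin and Hern\'andez \cite{BDH} applied the noncommutative Khintchine inequality to weak random potentials. Our adaptive conditioning is in the spirit of Eldan's stochastic localization \cite{El}.

\section{The scattering matrix and its standing waves}\label{sec:S}

\subsection{Scales and conventions}
Replacing $(V,h)$ by $(V/E,h/\sqrt E)$, we assume $E=1$. From now on we measure lengths in wavelengths. That is, we write $V(x)$ for $V(hx)$, and the operator becomes $\Delta+V-1$. Put $r=|x|$ and
$$
R=h^{-\alpha/(\alpha-1)},\qquad N=R^{d-1}=h^{-\alpha\gamma},\qquad \sigma=2\beta/\alpha-1\in(0,1/6).
$$
Fix $\eps\gg\kappa\gg\kappa'\gg\iota>0$, each sufficiently small in terms of $d,\alpha,\beta$ and the preceding ones, and set
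$$
\theta=R^{-\eps},\quad R_1=R^{1+\eps},\quad R_2=R^{1+2\eps},\quad L=R^{-\kappa'}R_2,\quad n=R^\kappa,\quad B=n^{1/1000}.
$$
Let $\Sigma=\{2R_2\le r\le5R_2\}$. An event is \emph{overwhelming} if its complement has probability $O(R^{-\infty})$. We write $X\prec Y$ if $X\le R^{C\iota}Y$ on an overwhelming event, with $C$ independent of $\iota$. In $R^{C\eps}$, $R^{C\kappa'}$ and $n^C$, the constant depends only on $d,\alpha,\beta$.

Let $\Phi(x)=\la hx\ra^{\alpha-1}hx$. A change of variables gives a white noise $\xi$ with
$$
W=\int\psi_y\,\xi(dy),\qquad \psi_y(x)=\la hx\ra^{-\beta}\psi(\Phi(x)-\Phi(y))\,|\det\Phi'(y)|^{1/2}.
$$
We write $W_\rho$ for the same integral over $|y|\ge\rho$. Define
$$
\ell(r)=(r/R)^{1-\alpha},\qquad t(r)=R^{-\sigma}(r/R)^{1-2\beta-d(\alpha-1)},\qquad a(y)=\int\psi_y(x)\,dx.
$$
For $|y|=r\gtrsim R^{1-\eps}$, the function $\psi_y$ is supported within distance $C\ell(r)$ of $y$, and
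$$
0\le\psi_y\lesssim a(y)\ell(r)^{-d},\qquad a(y)^2\asymp t(r)/r.
$$
In the same region
\begin{equation}\label{eq:sup}
|\partial^kV_0|\lesssim r^{-1-|k|}(r/R)^{1-\alpha},\qquad |W|+|W_\rho|\prec R^{-(1+\sigma)/2}(r/R)^{-\beta+\iota}.
\end{equation}

We use the noncommutative Khintchine inequality \cite{LP} in the following form, which results from taking a high Schatten norm. If the $g_x$ are independent standard Gaussians and the $C_x$ are operators with $\sum\|C_x\|_{\HS}^2\le R^Cv^2$, then
\begin{equation}\label{eq:Kh}
\Big\|\sum C_x^*C_x\Big\|+\Big\|\sum C_xC_x^*\Big\|\le v^2\quad\Longrightarrow\quad\Big\|\sum g_xC_x\Big\|\prec v.
\end{equation}
The same holds for white noise integrals. In particular, let $b,b'$ be Hilbert space valued functions on a shell $r\asymp\rho$, with $\|b\|\lesssim\rho^{\iota}$ and $\|\int bb^*\|\lesssim\rho^{1+2\iota}$, and likewise for $b'$. Let $\mu_y$, $|y|\asymp\rho$, be signed measures on the shell, of mass at most $a$, with $\int|\mu_y|\,dy\le a\,dx$. The Cauchy--Schwarz inequality bounds both variances in \eqref{eq:Kh} by $Ca^2\rho^{1+4\iota}$. Hence, with probability $1-O(\rho^{-\infty})$,
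\begin{equation}\label{eq:Kh2}
\Big\|\int\Big(\int b\,b'^*\,d\mu_y\Big)\xi(dy)\Big\|\le a\rho^{1/2+3\iota}.
\end{equation}

\subsection{Standing waves}
We refer to \cite{Ya} for stationary scattering theory. Let $\cR_0$ and $\cR$ be the outgoing resolvents of $\Delta$ and $\Delta+V$ at energy $1$. To a real spherical harmonic $Y$ of degree $l$ we attach the order $\nu=l+d/2-1$, and we set
$$
\cE Y=(\pi/2)^{1/2}r^{1-d/2}J_\nu(r)Y,\qquad \Psi=(1+\cR_0V)^{-1}\cE.
$$
Then $\Im\cR_0=\cE\cE^*$ and $\Im\cR=\Psi\Psi^*$, and $S_h$ is unitarily equivalent to
\begin{equation}\label{eq:S}
S=1-2i\,\cE^*V\Psi.
\end{equation}
This operator is unitary and equal to its transpose, so it has a real orthonormal eigenbasis $f_j$. Write $S=e^{2iD}$ with $Df_j=\delta_jf_j$. Since $\overline\Psi S=\Psi$, the operator
$$
U=\Psi e^{-iD}
$$
is real. The functions $Uf_j$ are the standing waves. From \eqref{eq:S} and $\Psi=\cE-\cR_0V\Psi$ we obtain
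\begin{equation}\label{eq:standing}
\cE^*VU=-\sin D,\qquad U=\cE\cos D-(\Re\cR_0)VU.
\end{equation}
Fix compact intervals $I\Subset I_1\Subset I_2\Subset I'\Subset(0,\pi)$, and let $\cV$ be the real span of the $f_j$ with $\delta_j\in I'$.

The only information that we need about the interior region is a crude bound, proved in Appendix \ref{app:res}. It implies a polynomial bound for $1_{r\le R^2}\Psi$ as well.

\begin{lemma}\label{lem:wegner}
For each $A$ there is $A'$ such that $\|1_{r\le R^2}\cR1_{r\le R^2}\|\le R^{A'}$ with probability $1-O(R^{-A})$.
\end{lemma}

Let $\Pi_\rho$ be the projection onto harmonics of order $\nu>\rho$. It commutes with $\cR_0$ and $\cE$. Let $\cL_\rho$ be the Euclidean space of functions on $r\ge8\rho$ with orthonormal basis $r^{1-d/2}J_\nu(r)Y$, $r^{1-d/2}Y_\nu(r)Y$, where $Y$ runs over orthonormal harmonics of order $\nu\le4\rho$. Write $\cL=\cL_{R_1}$. We record two consequences of Bessel's equation $y''+(1-(\nu^2-\frac14)r^{-2})y=0$.

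\begin{itemize}
\item[(B1)] For $u\in\cL_\rho$ and $s\ge8\rho$, the squares of the $L^2$ and $H^1$ norms of $u$ on $s\le r\le2s$ are comparable to $s\|u\|^2$. The basis functions $e_k$ satisfy $\sum_k(|e_k|^2+|\nabla e_k|^2)\lesssim(\rho/r)^{d-1}$.
\item[(B2)] If $q$ is supported in $r\le2\rho$, there is $q'$ supported in $r\le4\rho$ such that $\|q'\|\lesssim e^{-c\rho}\|q\|$, $\cE^*q'=\Pi_{4\rho}\cE^*q$, and $\cR_0q'=\Pi_{4\rho}\cR_0q$ on $r\ge4\rho$.
\end{itemize}

In (B1) the coefficient of the equation is monotone and comparable to $1$, so $y^2+y'^2$ is comparable to its limit at infinity. In (B2), the quantities $\cE^*q$ and $\cR_0q|_{r\ge4\rho}$ depend in each channel only on the pairing of $q$ with $J_\nu$. For $\nu>4\rho$ the function $y=\sqrt rJ_\nu$ is positive and increasing on $r\le3\rho$, with $y''\ge y/2$. Its norm on $r\le2\rho$ is therefore exponentially smaller than its norm on $r\le4\rho$, and we take $q'$ proportional to $J_\nu$ in each channel.

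\subsection{Waves outside the effective radius}
Split $\cR_0=\cR^{\rm lo}+T$ with a smooth cutoff in $\sqrt\Delta$, supported in $(1/2,3/2)$ and equal to $1$ near $1$. The operator $T$ is real and bounded on $L^2$. Let $\mathcal H$ be the space of functions $F:[1/2,3/2]\to L^2(\Sph)$ with
$$
\|F\|^2=\|F(1)\|^2+\int\|F(s)-F(1)\|^2|s-1|^{-1-\iota}ds<\infty,
$$
and let $(\cF q)(s)=\hat q(s\,\cdot)$. Then $\cF q=\int b(y)q(y)\,dy$, where $\|b(y)\|+\|\nabla b(y)\|\lesssim\la y\ra^\iota$.

If $q$ is supported in $r\le\rho$, the trace theorem bounds $\cF q(s)$ by $C\rho^{1/2}\|q\|$ and its $s$-derivative by $C\rho^{3/2}\|q\|$. Thus $\|\cF q\|\lesssim\rho^{(1+\iota)/2}\|q\|$, and $\cF\la r\ra^{-1/2-\iota}$ is bounded on $L^2$. By writing $F=F(1)+(F-F(1))$, one sees that integration of $\la F(s),F'(s)\ra$ against $(s-1-i0)^{-1}$ times a smooth cutoff is a bounded form on $\mathcal H$. Hence
$$
\cR^{\rm lo}=\cF^*J\cF,\qquad\cE=\cF^*J',
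$$
with $J,J'$ bounded. Summing \eqref{eq:Kh2} over dyadic shells, with $d\mu_y=\psi_y\,dx$, gives
\begin{equation}\label{eq:FWF}
\|\cF W_\rho\cF^*\|\prec t(\rho)^{1/2},\qquad R^{1-\eps}\le\rho\le R^2.
\end{equation}

Let $X=\cF^*\mathcal H+L^2$, and define the norms
\begin{gather*}
\|u\|_X=\inf_{u=\cF^*F+g}\big(\|F\|+R^{\sigma/4}\|g\|\big),\qquad \|q\|_*=\|\cF q\|+R^{\sigma/4}\|q\|,\\
\wn u\rho=\|r^{-1/2-\iota}u\|_{L^2(r\ge\rho)}.
\end{gather*}
Then $\wn u1\lesssim\|u\|_X$ and $\|\cR_0q\|_X+\|\cE^*q\|\lesssim\|q\|_*$. Also $\|q\|_*\lesssim\|r^{1/2+\iota}q\|$ if $q$ is supported in $r\ge R^{1/2}$. Put $V_\rho=1_{r\ge\rho/2}V_0+W_{\rho/2}$, which equals $V$ on $r\ge\rho$. From \eqref{eq:sup} and \eqref{eq:FWF} we get
\begin{align}
\|V_\rho u\|_*&\prec\theta\|u\|_X,&&R^{1+\eps/2}\le\rho\le R_1,\label{eq:contr}\\
\wn{\cR_0W_\rho u}R+\|\cE^*W_\rho u\|&\prec t(\rho)^{1/2}\|u\|_X,&&R\le\rho\le R^{1+3\eps}.\label{eq:leak}
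\end{align}

\begin{proposition}\label{prop:ext}
We have $\|1_\Sigma\cR1_\Sigma\|+\|1_\Sigma U\|^2\prec R_2$. On an overwhelming event there is a linear map $U^\flat:\cV\to\cL$ with $\|U^\flat f\|\asymp\|f\|$ and the following property. On $r\ge8R_1$, the functions $Uf$ and $Uf-U^\flat f$ are restrictions of elements of $X$ of norm $\prec\|f\|$ and $\prec\theta\|f\|$ respectively.
\end{proposition}

\begin{proof}
Let $u=\Psi f+\cR g$, where $g$ is supported in $\Sigma$ and $\|f\|+R_2^{1/2}\|g\|=1$. For $R^{1+\eps/2}\le\rho\le R_1$ put $m(\rho)=\rho^{-1/2}\|u\|_{L^2(\rho/2\le r\le3\rho)}$. Take a cutoff $\chi$ equal to $0$ on $r\le\rho$ and to $1$ on $r\ge2\rho$, and let $q=[\Delta,\chi]u$. Elliptic regularity gives $\|q\|\lesssim\rho^{-1/2}m(\rho)$, and
$$
\chi u=\cE f+\cR_0(g+q)-\cR_0V_\rho\chi u.
$$
By \eqref{eq:contr}, $\|\chi u\|_X\prec1+m(\rho)$, and the last term has $X$ norm $\prec\theta(1+m(\rho))$. Since $(1-\chi)u$ has compact support,
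\begin{equation}\label{eq:flux}
\cE^*(g+q-V_\rho\chi u)=\cE^*(g-Vu)=\tfrac1{2i}(S-1)f+\Psi^tg.
\end{equation}

Suppose first that $g=0$. Then $\|\cE^*q\|\prec1+\theta m(\rho)$. By (B2), on $r\ge8\rho$ the function $\cR_0q$ is an element of $\cL_\rho\otimes\mathbb C$ of norm $\lesssim\|\cE^*q\|$, up to an exponentially small error. By (B1),
$$
m(16\rho)\prec1+\theta m(\rho).
$$
We iterate this about $\eps\log R/(2\log16)$ times, starting from the polynomial bound of Lemma \ref{lem:wegner}. We find $m(R_1)\prec1$, and hence $\|\chi u\|_X\prec1$ for $\rho=R_1$. In particular $\|1_\Sigma\Psi\|^2\prec R_2$. For general $g$ it follows that $\|\Psi^tg\|\prec1$, and the same iteration proves the bound on $\cR$.

Now take $\rho=R_1$, $g=0$ and $f=e^{-iD}f'$, with $f'$ a unit vector in $\cV$, so that $u=Uf'$. By \eqref{eq:flux} and (B2), $\|\Pi_{4\rho}(S-1)\|\prec\theta$. As $S-1$ has a bounded inverse on $\cV\otimes\mathbb C$, we get $\|\Pi_{4\rho}f\|\prec\theta$. So on $r\ge8\rho$, the function $u$ differs from
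$$
w=(1-\Pi_{4\rho})(\cE f+\cR_0q)\in\cL\otimes\mathbb C
$$
by an element of $X$ of norm $\prec\theta$. By \eqref{eq:flux}, $\|\cE^*q\|\le2$, so $\|w\|\asymp1$. Since $u$ is real, (B1) gives $\|\Im w\|\prec\theta$. Put $U^\flat f'=\Re w$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

The plan is to add to $V$ an independent Gaussian potential supported in $\Sigma$. It will be weak enough to leave the law of $V$ almost unchanged, and strong enough to move each phase shift through many spacings.

We call the points of $R^{-1}\ZZ^d\cap\{3R_2\le r\le4R_2\}$ \emph{sites}. Their number is $M$, and $\av$ denotes the average over them. Fix an even function $0\le\varphi\in C_c^\infty(|y|<1/2)$ of integral $1$. For a site $x$ define
$$
P_x(\zeta)=\big(|\zeta|^4-4(\zeta\cdot\hat x)^2\big)^{k_0},\qquad \varphi_x=\big(P_x(-i\partial)\varphi\big)(\cdot-x),\qquad p_x=\frac1{a(x)}\int\varphi_x(y)\psi_y\,dy,
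$$
where $k_0=\lceil1/\kappa'\rceil$. The functions $p_x$ are bounded and supported in the unit ball $B_x$ about $x$. The factor $P_x$ makes them nearly invisible to waves which travel radially. Put
$$
\fa=t(R_2)R_2^{1-d},\qquad A_x=-(B^{1/2}\fa)^{-1}U^*p_xU\quad\text{as a symmetric form on }\cV.
$$

\begin{definition}
A family of bilinear forms $A_x$ is \emph{dominated} by linear maps $Z_x$ into Hilbert spaces if $|A_x(f,f')|\le\|Z_xf\|\|Z_xf'\|$. It has \emph{size} at most $c$ if this holds with $\|\av Z_x^*Z_x\|\le c$.

A symmetric family is \emph{nondegenerate at} $z$ if the following holds for every symmetric matrix $A$ of rank at most $n^6$ such that $\|(D-z)f\|\le\theta\|f\|$ on the range of $A$:
$$
|\Tr AA_x|\ge\|A\|_{\HS}/B\quad\text{for at least half of the sites.}
$$
\end{definition}

Size is subadditive, as one sees by taking direct sums. If $u,u':\cV\to L^2(\Sigma)$ are linear maps, then
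\begin{equation}\label{eq:size}
u^*p_xu'\quad\text{has size}\ \lesssim R_2^{-d}\|u\|\|u'\|;
\end{equation}
take $Z_xf=C(s\,uf,s^{-1}u'f)|_{B_x}$ and optimize in $s$.

The first two of our three propositions are proved in Sections \ref{sec:density} and \ref{sec:waves}.

\begin{proposition}\label{prop:count}
For every compact interval $J\subset(0,\pi)$ and $e>0$, the event $|N^{-1}\#\{j:\delta_j\in J\}-\mu(J)|\le e$ is overwhelming.
\end{proposition}

\begin{proposition}\label{prop:nondeg}
On an overwhelming event, the family $A_x$ has size at most $1$ and is nondegenerate at every $z\in I'$.
\end{proposition}

Fix $O$ and $e>0$. We call a nondecreasing sequence $(\lambda_j)$ \emph{good} if, with $O_j$ formed from this sequence,
$$
\Big|\sum_{\lambda_j\in[0,1)}(O_j-\la O\ra)\Big|\le e\,\#\{j:\lambda_j\in[0,1)\}+n^{0.995}.
$$
Two sequences \emph{agree to within $s$ on $J$} if, after a shift of indices, $|\lambda_j-\lambda_j'|\le s$ whenever $\lambda_j$ or $\lambda_j'$ lies in $J$. The third proposition, proved in Section \ref{sec:matrix}, concerns matrices only.

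\begin{proposition}\label{prop:matrix}
Let $D$ and $A_x$ be deterministic real symmetric matrices of polynomial dimension, with $\|D\|\le\pi$ and $A_x$ nondegenerate at $z\in I'$. Let $R^{-C_0}\le\eta\le n/N$ and $\tau=\eta^2/(nB^6)$. For a standard Gaussian vector $g=(g_x)$ let
$$
H=D+(\tau/M)^{1/2}\Big(\sum_xg_xA_x+n^{-10}H_2(g)\Big),
$$
where $H_2$ is a symmetric matrix polynomial of bounded degree. Suppose that $\|H-D\|\prec R^{-1/4}$. Suppose also that $A_x$ and $\partial H_2/\partial g_x$ are dominated by polynomials $Z_x(g)$ of bounded degree with $\|\av Z_x^*Z_x\|\prec1$. Then on an overwhelming event either
$$
\Tr(|H-z|+\eta)^{-1}>C_0n/\eta,
$$
or every sequence which agrees with the spectrum of $(H-z)/\eta$ to within $n^{-4/3}$ on $[-2,2]$ is good.
\end{proposition}

For $\tau\le(n/N)^2$, and $g$ independent of $\xi$, the added potential is
$$
V'=(\tau/M)^{1/2}(B^{1/2}\fa)^{-1}\sum_xg_xp_x.
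$$
Its pointwise variance is $\lesssim\tau\fa^{-2}R_2^{-d}\le R^{-d+2\sigma+C\eps}$. Since $d\ge3$,
\begin{equation}\label{eq:Vprime}
R_2\|V'\|_\infty\prec R^{-1/2+\sigma+C\eps}\le R^{-1/3}.
\end{equation}

\begin{lemma}\label{lem:add}
(i) For every measurable set $\mathcal A$ of potentials, $\PP(V\in\mathcal A)\lesssim\PP(V+V'\in\mathcal A)^{1/2}$.

(ii) On an overwhelming event, $\delta\in I_2$ is a phase shift of $V+V'$ exactly when it is an eigenvalue, with the same multiplicity, of the matrix
$$
H(\delta)=D-U^*V'(1+\Gamma(\delta)V')^{-1}U\quad\text{on }\cV.
$$
Here $\Gamma(\delta)$ is a real symmetric operator on $L^2(\Sigma)$, independent of $g$, with $\|\Gamma\|+\|\partial_\delta\Gamma\|\prec R_2$.
\end{lemma}

\begin{proof}
(i) The potential $V+V'$ arises by adding $(\tau/M)^{1/2}(B^{1/2}\fa)^{-1}\sum g_x\varphi_x/a(x)$ to $\xi$. The new noise has covariance $1+\mathcal C$ with $\mathcal C\ge0$. The kernel of $\mathcal C$ is supported in $\Sigma\times\Sigma$ within distance $1$ of the diagonal, and is bounded by $R^{1-d+3\sigma+C\eps}$. Hence $\|\mathcal C\|_{\HS}\le R^{1-d/2+3\sigma+C\eps}\le1$. If $c_i$ are the eigenvalues of $\mathcal C$, the density of the old law with respect to the new one has squared $L^2$ norm $\prod(1+c_i)(1+2c_i)^{-1/2}\le e^{1/2}$. Now apply the Cauchy--Schwarz inequality.

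(ii) Let $\mathcal K=U^*V'(1+(\Re\cR)V')^{-1}U$ on $L^2(\Sph)$. It is small, by \eqref{eq:Vprime} and Proposition \ref{prop:ext}. Since $\Im\cR=UU^*$, the new scattering matrix is
$$
S-2i\Psi^tV'(1+\cR V')^{-1}\Psi=e^{iD}(1-i\mathcal K)(1+i\mathcal K)^{-1}e^{iD}.
$$
Its eigenvectors with eigenvalue $e^{2i\delta}$ are $e^{-iD}(1+i\mathcal K)f$, where
\begin{equation}\label{eq:eig}
\sin(\delta-D)f+\cos(\delta-D)\mathcal Kf=0.
\end{equation}
The function $c_\delta(\lambda)=\cot(\delta-\lambda)-1_{I'}(\lambda)/(\delta-\lambda)$ and its $\delta$-derivative are bounded for $\delta\in I_2$ and $\lambda\in[0,\pi)$. Put $\Gamma(\delta)=\Re\cR+Uc_\delta(D)U^*$, and make the invertible substitution $f'=f+c_\delta(D)\mathcal Kf$. Then $\mathcal Kf=U^*V'(1+\Gamma V')^{-1}Uf'$. Equation \eqref{eq:eig} says that $f'\in\cV\otimes\mathbb C$ and $(\delta-D)f'=-1_{I'}(D)\mathcal Kf$, that is, $H(\delta)f'=\delta f'$.
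\end{proof}

By \eqref{eq:Vprime}, $\|\partial_\delta H(\delta)\|\le R^{-1/2}$. The new phase shifts in $I_2$ are therefore the fixed points of the contractions $\delta\mapsto\lambda_j(H(\delta))$, where $\lambda_j$ denotes the ordered eigenvalues. We first use this to exclude extremely small gaps.

\begin{lemma}\label{lem:gap}
For each $A$ there is $A'$ such that, with probability $1-O(R^{-A})$, the phase shifts in $I_1$ are simple and $R^{-A'}$-separated.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:add}(i) we may replace $V$ by $V+V'$, where $\tau$ is a large negative power of $R$. Condition on a $V$ for which Propositions \ref{prop:ext}, \ref{prop:count} and \ref{prop:nondeg} hold. The phase shifts in $I_1$ are within $\tau R^C$ of the eigenvalues $\lambda_j$ of $D+(\tau/M)^{1/2}\sum g_xA_x$. In this proof $C$ does not depend on $\tau$.

Let $e_j$ be the eigenvectors. The function $F_j(g)=\sum_{i>j}\lambda_i$ is convex, with gradient at most $\sqrt\tau R^C$. Wherever it is twice differentiable, the variational principle, applied to the span of $e_j$ and $e_{j+1}$, gives
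$$
\sum_x\frac{\partial^2F_j}{\partial g_x^2}\ge2\tau\,\frac{\av\la e_j,A_xe_{j+1}\ra^2}{\lambda_{j+1}-\lambda_j}.
$$
By convexity and integration by parts, the left side has expectation at most $\EE\,g\cdot\nabla F_j\le\sqrt\tau R^C$. Suppose that $\lambda_j\in I_2$, and that the gap and the perturbation are both less than $\theta/4$. Then nondegeneracy, with $A=e_j\otimes e_{j+1}+e_{j+1}\otimes e_j$, bounds the numerator below by $1/(4B^2)$. So all gaps in $I_2$ exceed $\tau^{3/4}$, except with probability $\tau^{1/4}R^C+O(R^{-\infty})$. This suffices, since $\tau^{3/4}\gg\tau R^C$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For a dyadic interval $J=[z,z+\eta)$ meeting $I$, put
$$
\mathcal N(J)=\sum_{\delta_j\in I_1}\frac\eta{|\delta_j-z|+\eta}.
$$
We claim that if $R^{-C}\le\eta\le n/N$, then on an overwhelming event either $\mathcal N(J)>n$ or the sequence $(\delta_j-z)/\eta$ is good.

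By Lemma \ref{lem:add}(i) it is enough to prove the claim for $V+V'$, with $\tau=\eta^2/(nB^6)$. Condition on $V$ as in the last proof. Expand $H(z)$ in a Neumann series, and let $H$ be a truncation of bounded degree with error at most $\eta/R$. It has the form required in Proposition \ref{prop:matrix}, and $\partial H_2/\partial g_x$ is a sum of the forms
$$
\pm n^{10}(B^{1/2}\fa)^{-1}\big((\Gamma V')^iU\big)^*p_x(\Gamma V')^jU,\qquad i+j\ge1.
$$
By \eqref{eq:size} and \eqref{eq:Vprime}, these are dominated by polynomials in $g$ and have size $\prec R^{-1/2+2\sigma+C\eps}\le1$. Thus Proposition \ref{prop:matrix} applies. The phase shifts in $I_1$ satisfy
$$
|\delta_j-\lambda_j(H)|\le R^{-1/2}(|\delta_j-z|+\eta).
$$
The other eigenvalues of $H$ are at distance $\gtrsim1$ from $z$, and there are $O(N)$ of them. So $\eta\Tr(|H-z|+\eta)^{-1}\lesssim\mathcal N(J)+n$, and the claim follows.

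Fix $A$. With probability $1-O(R^{-A})$, the conclusion of Lemma \ref{lem:gap} holds, and the claim holds for all $J$ with $R^{-A'}/2\le\eta\le n/N$. For the shortest of these intervals $\mathcal N(J)\lesssim\log R$. Hence $I$ is covered by the maximal dyadic intervals with $\eta\le n/N$ and $\mathcal N(J)\le n$, and the rescaled sequence is good for each of them.

We count these maximal intervals. There are $O(N/n)$ of the greatest allowed length. Each of the others has a parent with $\mathcal N>n$. At any one scale, $\sum_J\mathcal N(J)\lesssim N\log R$, and there are $O(\log R)$ scales. The total number is therefore $O(N\log^2R/n)$. Each contains at most $2n$ phase shifts, so the two at the ends of $I$ are negligible. Summing over the intervals gives
$$
\Big|\sum_{\delta_j\in I}(O_j-\la O\ra)\Big|\le e\,\#\{j:\delta_j\in I\}+o(N).
$$
Since $e$ and $A$ are arbitrary, Proposition \ref{prop:count} completes the proof.
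\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:as}]
Fix $I$, $O$ and $e_0$, and let $\mathcal B'$ be the set of $h<1$ at which the event in the Main Theorem occurs. Then $\EE\int_{\mathcal B'}h^{-A}dh<\infty$ for every $A$, so almost surely $|\mathcal B'\cap(0,h)|=O(h^\infty)$. The same applies to Proposition \ref{prop:count}. Take a countable family of $(I,O,e_0)$ which determines convergence, and let $\mathcal B$ be the union of the corresponding sets $\mathcal B'$, each restricted to a sufficiently short interval $(0,h')$. This proves the first statement. The normalized spacing is a continuous function of $m-1$ consecutive ratios. For the COE, the mean of $m$ consecutive gaps tends to $1$ in probability, and the second statement follows.
\end{proof}

\section{Waves scattered by the tail}\label{sec:waves}

Here we prove Proposition \ref{prop:nondeg}. We regard $U$ as a map on $\cV$, and write $\|\cdot\|_\Sigma$ for the norm of a map into $L^2(\Sigma)$.

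\subsection{Removing the direct wave}
For a linear map $F$ from $\cV$ to decaying real functions, put $\bG F=(\Re\cR_0)F+\cE\cE^*F\cot D$. Then \eqref{eq:standing} reads $U=-\bG VU$. Define the singly scattered wave
$$
v=-\bG W_LU^\flat,\qquad\text{and let}\quad\omega=(t(L)R_2)^{1/2}.
$$
By \eqref{eq:leak}, $\|v\|_\Sigma\prec\omega$. The next two lemmas show that $v$ accounts for the part of $U$ with high angular momentum, and that $p_x$ sees only this part.

\begin{lemma}\label{lem:high}
$\|\Pi_{4L}(U-v)\|_\Sigma\prec\theta\omega$.
\end{lemma}

\begin{proof}
Let $\rho\asymp L$. By (B2) and Lemma \ref{lem:wegner}, on $r\ge8\rho$ we have
\begin{equation}\label{eq:high}
\Pi_{4\rho}U=-\bG1_{r\ge2\rho}\Pi_{4\rho}V_0U-\Pi_{4\rho}\bG W_\rho U,
\end{equation}
up to an exponentially small error. On a fixed sphere, consider $F=\Pi_{4\rho}V_0(1-\Pi_\rho)$. Its commutator with the spherical Laplacian has norm $O(\rho\|V_0\|_{C^2})$. That Laplacian is at least $15\rho^2$ on the range of $\Pi_{4\rho}$, and at most $\rho^2$ on the range of $1-\Pi_\rho$. Hence $\|F\|\lesssim\rho^{-1}\|V_0\|_{C^2}$. By \eqref{eq:sup}, the first term on the right of \eqref{eq:high} has weighted norm $\prec\theta\wn{\Pi_\rho U}{2\rho}+\rho^{-1}$. Together with \eqref{eq:leak}, this gives
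$$
\wn{\Pi_{4\rho}U}{8\rho}\prec\theta\wn{\Pi_\rho U}{2\rho}+t(L)^{1/2}.
$$
After $\lceil1/\eps\rceil$ iterations we obtain $\wn{\Pi_LU}{2L}\prec t(L)^{1/2}$. Now use \eqref{eq:high} with $\rho=L$. The first term is $\prec\theta t(L)^{1/2}$. So is the effect of replacing $U$ by $U^\flat$ in the second, by \eqref{eq:leak} and Proposition \ref{prop:ext}.
\end{proof}

\begin{lemma}\label{lem:select}
Let $u,u'$ be linear maps on $\cV$ with $\|u\|_\Sigma+R^{1/2}\|(\Delta-1)u\|_\Sigma\prec R_2^{1/2}$, and likewise for $u'$. If $\Pi_{4L}u=0$, then $u^*p_xu'$ has size $\prec R^{-1/2}R_2^{1-d}$.
\end{lemma}

\begin{proof}
Linearizing $\Phi$ at $x$ gives
\begin{equation}\label{eq:px}
p_x=\big(P_x(-i\partial)\tilde\varphi\big)(\cdot-x)+O(R^{-1}),
\end{equation}
where $\tilde\varphi$ is the convolution of $\varphi$ with a probability density of width $O(\ell(R_2))$. On the ball of radius $2$ about $x$, write $uf=w+w_1$, where $(\Delta-1)w=0$ and $\|w_1\|\lesssim\|(\Delta-1)uf\|$ in $L^2$ of that ball. Similarly write $u'f'=w'+w_1'$. The terms involving $w_1$, $w_1'$ or the error in \eqref{eq:px} have the required size, as in \eqref{eq:size}.

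It remains to bound $P_x(-i\partial)(ww')$ on $B_x$. Let $\zeta=\zeta_1+\zeta_2$. Modulo $|\zeta_1|^2-1$ and $|\zeta_2|^2-1$, we have $|\zeta|^2\equiv2\zeta\cdot\zeta_1$, and so
$$
|\zeta|^4-4(\zeta\cdot\hat x)^2\equiv4(\zeta\cdot\zeta_1)^2-4(\zeta\cdot\hat x)^2|\zeta_1|^2.
$$
The right side lies in the ideal generated by the components of $\zeta_1$ orthogonal to $\hat x$. Thus $P_x(-i\partial)(ww')$ is a sum of products in which $w$ carries at least $k_0$ derivatives orthogonal to $\hat x$.

Near $x$, each such derivative equals $|x|^{-1}\Omega+O(R^{-1})\nabla$, with $\Omega$ a rotation field. Rotation fields preserve the Helmholtz equation. By interior elliptic estimates, any such derivative of $w$ is bounded on $B_x$ by a constant times
$$
R_2^{-k_0}\sum\|\Omega_1\cdots\Omega_{k_0}uf\|+\|w_1\|+R^{-1}\|uf\|,
$$
with $L^2$ norms on the larger ball. On $\Sigma$, each rotation field costs a factor $O(L)$ when applied to $u$, and $(L/R_2)^{k_0}\le R^{-1}$. Averaging over the sites proves the lemma.
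\end{proof}

The bounds assumed in Lemma \ref{lem:select} hold for $U$ and $v$, by \eqref{eq:sup}, and they are preserved by $\Pi_{4L}$. So we may pass from $U$ to $\Pi_{4L}U$, then to $\Pi_{4L}v$, and then to $v$. We conclude that, on an overwhelming event,
\begin{equation}\label{eq:UtoV}
U^*p_xU-v^*p_xv\quad\text{has size at most }n^{-5}\fa.
\end{equation}
The family $v^*p_xv$ has size $\prec\omega^2R_2^{-d}\le R^{C\kappa'}\fa$. Hence $A_x$ has size at most $1$.

\subsection{Reduction to a quadratic form in the noise}
To prove nondegeneracy we may take $z$ in a $\theta$-net of $I'$, provided that we allow $\|(D-z)f\|\le2\theta\|f\|$. Fix such a $z$. Let $G_z$ be the convolution kernel of $\Re\cR^{\rm lo}+(\cot z)\cE\cE^*$. It is smooth, and
\begin{equation}\label{eq:Gz}
G_z(x)=|x|^{-(d-1)/2}\big(\Re(c_ze^{i|x|})+O(|x|^{-1})\big),\qquad|c_z|\asymp1.
\end{equation}
All its derivatives are $O(\la x\ra^{-(d-1)/2})$. For $u\in\cL$ set
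$$
v_z(u)=-\int_{L\le|y|\le n^{10}R_2}G_z(\cdot-y)\,a(y)u(y)\,\xi(dy).
$$
For $f$ as above we claim that
\begin{equation}\label{eq:white}
\|vf-v_z(U^\flat f)\|_{L^2(\Sigma)}\prec n^{-10}\omega\|f\|,\qquad\|v_z\|_\Sigma\prec\omega.
\end{equation}
Indeed, replacing $\cot D$ by $\cot z$ costs $\theta\omega$. Discarding $W_{n^{10}R_2}$ costs $n^{-10}\omega$, by \eqref{eq:leak}. Discarding $T$ costs $O(1)$, by \eqref{eq:sup}. Finally we replace $\psi_y$ by the point mass $a(y)$ at $y$. Let $b'(y)$ be evaluation at $y$ on $\cL$. The resulting error in $\cF Wu$ is an integral of $\nabla(bb'^*)$ along segments of length $O(\ell)$ starting at $y$. So (B1) and \eqref{eq:Kh2}, with $a$ replaced by $C\ell a$, show that this step costs $\ell(L)\omega\le\theta\omega$. The second bound in \eqref{eq:white} is also a case of \eqref{eq:Kh2}.

Let $A$ be as in the definition of nondegeneracy, with $\|A\|_{\HS}=1$. Its trace norm is at most $n^3$. Write $U^\flat AU^{\flat*}=\sum_{i\le n^6}c_iu_i\otimes u_i$, with $u_i$ orthonormal in $\cL$. Then $\sum c_i^2\asymp1$. Put
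$$
q_x=\fa^{-1}\sum_ic_i\int p_x\,v_z(u_i)^2.
$$
By \eqref{eq:UtoV} and \eqref{eq:white}, $\av|B^{1/2}\Tr AA_x+q_x|=o(1)$. It is therefore enough to find $c_0>0$ such that, on an overwhelming event,
\begin{equation}\label{eq:goal}
\text{for all such }(c_i,u_i),\text{ we have }|q_x|\ge c_0\text{ at three quarters of the sites.}
\end{equation}
The uniformity is necessary because the $u_i$ depend on the noise. We treat fixed $(c_i,u_i)$ first.

\begin{lemma}\label{lem:var}
There is $c_0>0$ such that $\av\PP(|q_x|\le2c_0)\le1/10$ for every deterministic choice of $(c_i,u_i)$.
\end{lemma}

\begin{proof}
A Gaussian polynomial $q$ of degree two satisfies $\PP(|q|\le s)\lesssim(s^2/\Var q)^{1/4}$, by the Carbery--Wright inequality \cite{CW}. So it suffices to bound $\Var q_x$ below outside an arbitrarily small fraction of the sites. Let
$$
\mathbf A(y,y')=\sum c_iu_i(y)u_i(y'),\qquad K_x(y,y')=R_2^{d-1}\int p_x(x')G_z(x'-y)G_z(x'-y')\,dx'.
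$$
The variance of a double Wiener integral is twice the squared $L^2$ norm of its kernel. Retaining only $R_2\le|y|,|y'|\le2R_2$, we obtain
$$
\Var q_x\gtrsim R_2^{-2}\iint\mathbf A^2K_x^2\,dy\,dy',\qquad\text{while}\quad R_2^{-2}\iint\mathbf A^2\,dy\,dy'\asymp1
$$
by (B1). We claim that for each $s>0$ there is $c>0$ such that, for all these $y,y'$, we have $|K_x(y,y')|\ge c$ outside a fraction $s$ of the sites. The lemma then follows from Fubini's theorem and Markov's inequality.

Let $e,e'$ be the unit vectors along $x-y$ and $x-y'$. By \eqref{eq:px} and \eqref{eq:Gz}, up to a factor comparable to $1$ and an error $o(1)$, $K_x$ equals
\begin{equation}\label{eq:Kx}
(P_x\hat\varphi)(e+e')\Re\big(c_z^2e^{i(|x-y|+|x-y'|)}\big)+(P_x\hat\varphi)(e-e')\,|c_z|^2\cos(|x-y|-|x-y'|).
\end{equation}
Note that $\hat\varphi>0$ on $|\zeta|\le2$, and that $e\cdot\hat x,\ e'\cdot\hat x\ge1/2$. At $\zeta=e+e'$ the factor $|\zeta|^2+2\zeta\cdot\hat x$ of $P_x$ is thus positive. The other factor is
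$$
|\zeta|^2-2\zeta\cdot\hat x=2(e-\hat x)\cdot(e'-\hat x).
$$
This is analytic in $x$ on $|x|>2R_2$. It is not identically zero, because its leading term at infinity is $2|x|^{-2}(y\cdot y'-(\hat x\cdot y)(\hat x\cdot y'))$. After scaling by $R_2$ the parameters $y,y'$ range over a compact set. So the first coefficient in \eqref{eq:Kx} is bounded below outside a small fraction of the shell, uniformly in $y,y'$.

On a unit cube in $x$, the expression \eqref{eq:Kx} is within $o(1)$ of a trigonometric polynomial with frequencies $\pm(e+e')$ and $\pm(e-e')$. The frequency $e+e'$ is separated from the other three. Where its coefficient is bounded below, these polynomials form a compact family of nonzero analytic functions, so their sublevel sets have uniformly small measure. As the sites have spacing $1/R$, the claim follows.
\end{proof}

\subsection{Uniformity in the incident wave}
Let $Z_x(u)=\fa^{-1/2}(v_z(u_i)|_{B_x})_{i\le n^6}$. Take a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and define on $L^2(B_x)^{n^6}$
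$$
h_x(Z)=\chi\Big(c_0^{-1}\sum c_i\int p_xZ_i^2\Big)\,\chi(\|Z\|/n^6).
$$
These functions have Lipschitz constant at most $n^C$. By \eqref{eq:white}, $\av\|Z_x(u)\|^2\le n^6B$, so the second factor equals $1$ at all but $o(M)$ sites. Thus \eqref{eq:goal}, and with it Proposition \ref{prop:nondeg}, follows from Lemma \ref{lem:var} and the next lemma.

\begin{lemma}\label{lem:unif}
On an overwhelming event, $\av h_x(Z_x(u))=\av\EE h_x(Z_x(u))+o(1)$, uniformly over all bounded $(c_i)$ and all tuples $u=(u_i)$ in the unit ball of $\cL$. The expectation is taken with $c$ and $u$ fixed.
\end{lemma}

\begin{proof}
Let $N_i=R_i^{d-1}$. Rescale $y$ by $R_2$, multiply the elements of $\cL$ by $N_2^{1/2}$, and view $u$ as a vector valued function on $\mathcal Y=\{R^{-\kappa'}\le|y|\le n^{10}\}$. Then
$$
Z_x(u)=\int_{\mathcal Y}u(y)\otimes k_x(y)\,\xi(dy),\qquad k_x(y)\in H^d(B_x),
$$
where $\xi$ is again white noise. This formula makes sense for every bounded $u$. By (B1), $\|u\|_{L^2}\le n^C$ and $\sum_k|e_k(y)|^2\le n^CN_1$. The weighted $L^2$ bounds for $\cR^{\rm lo}$ and $\cE$, and the decay of $G_z$, give
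\begin{equation}\label{eq:kernel}
\av\Big\|\int\phi\,k_x\,dy\Big\|_{L^2}^2\le\frac{n^C}{N_2}\|\phi\|^2_{L^2(\mathcal Y)},\qquad\av\|k_x(y)\|_{H^d}^{2+1/d}\le n^C.
\end{equation}
So the map from the noise to $(Z_x(u))_x$, with the mean square norm, has Lipschitz constant $n^CN_2^{-1/2}\|u\|_\infty$, and $\av\EE\|Z_x(u)\|^2\le n^C\|u\|_{L^2}^2$. We may restrict $u$ to a net of polynomially small mesh and log-cardinality $n^CN_1$. Similarly we restrict $c$ to a net of log-cardinality $n^C$.

Concentration is poor where $u$ is large, but the large values of $u$ have little entropy. We therefore decompose $u$ by size. Let $Q=R^{\eps/10}$, so that $n^C\ll Q$ and $N_2/N_1\ge Q^{20}$. Put
$$
s_j=(QN_1)^{1/2}Q^{-j},\qquad\mathcal H_j=Q^3N_1/s_j^2,
$$
and let $J=O(1)$ be the first index with $s_J\le1/Q$. Note that $|u|\le s_0$. A standard Gaussian element of $\cL$ has expected supremum at most $n^CN_1^{1/2}$. By the dual Sudakov inequality \cite{LT}, the unit ball of $\cL$ has an $s$-net in the supremum norm of log-cardinality at most $n^CN_1/s^2$. So we may choose tuples $u^{(j)}$ in the unit ball with $\|u-u^{(j)}\|_\infty\le s_j/Q$, in such a way that $(u^{(1)},\dots,u^{(j)})$ takes at most $e^{\mathcal H_j}$ values.

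Define disjoint sets $\Omega_j=\{|u^{(j)}|\ge s_j\}\setminus\Omega_{<j}$, where $\Omega_{<j}=\bigcup_{1\le i<j}\Omega_i$. Then $|\Omega_{\le j}|\le n^C/s_j^2$, and
\begin{equation}\label{eq:levels}
u=\sum_{j=1}^Ju^{(j)}1_{\Omega_j}+\sum_{j=2}^J(u^{(j)}-u^{(j-1)})1_{\Omega_{<j}}+\big(u-u^{(J)}1_{\Omega_{\le J}}\big).
\end{equation}
Give the last term the index $J+1$. A term of index $j$ is bounded by $2Qs_j$ and takes at most $e^{\mathcal H_j}$ values. For such a term, the square of the Lipschitz constant above is at most
\begin{equation}\label{eq:Lip}
n^CQ^2s_j^2/N_2\le Q^{-10}/\mathcal H_j.
\end{equation}
The terms outside the first sum in \eqref{eq:levels} have $L^2$ norm at most $n^C/Q$. By Gaussian concentration, \eqref{eq:Lip} and a union bound, their contributions to $Z$ are at most $n^C/Q$ in mean square, uniformly in $u$. The same is true in expectation. We may thus replace $Z_x(u)$ by $\sum_jZ_x^{(j)}$, where $Z_x^{(j)}=Z_x(u^{(j)}1_{\Omega_j})$. For fixed $u$ these summands are independent. Put
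$$
F_j=\av\EE\Big[h_x\Big(\sum_iZ_x^{(i)}\Big)\,\Big|\,\xi\text{ on }\Omega_{\le j}\Big].
$$
We must show that $F_j-F_{j-1}=o(1)$ uniformly, for each $j$.

This difference depends on the levels $i>j$ only through the covariances $(C_x)$ of $\sum_{i>j}Z_x^{(i)}$. The family $(C_x)$ lies in $n^C$ times the convex hull of $0$ and the families $(ww^t\otimes k_x(y)k_x(y)^*)_x$, where $|w|=1$ and $y\in\mathcal Y$. By \eqref{eq:kernel}, these are bounded by $n^C$ in the space of $L^{1+1/(2d)}$ functions of the site with values in the Hilbert--Schmidt operators on $(H^d)^{n^6}$. This space has nontrivial type. By Maurey's sampling argument \cite{P81}, $(C_x)$ can be approximated to any prescribed negative power of $n$ by an average of $n^C$ such families. Discretizing $w$ and $y$, we get a net of log-cardinality $n^C$ for the possible $(C_x)$.

The embedding $H^d(B_x)\to L^2(B_x)$ is Hilbert--Schmidt, so the approximation also holds in the averaged trace norm on $L^2$. Gaussian vectors with covariances $C,C'$ can be coupled with mean square distance $\|C^{1/2}-C'^{1/2}\|^2_{\HS}\le\Tr|C-C'|$. Replacing $(C_x)$ by a point of the net therefore changes $F_j$ and $F_{j-1}$ by $o(1)$.

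After this replacement there are at most $e^{2\mathcal H_j}$ differences to consider. Conditionally on the noise in $\Omega_{<j}$, each is a centred Lipschitz function of the noise in $\Omega_j$. By \eqref{eq:Lip} its modulus exceeds $1/Q$ with probability at most $2e^{-Q\mathcal H_j}$. A union bound finishes the proof.
\end{proof}

\section{The spacing of eigenvalues}\label{sec:matrix}

In this section we prove Proposition \ref{prop:matrix}. All random variables here have polynomially bounded moments, so that $\prec$ passes to conditional expectations. We use hypercontractivity in the following form: a nonnegative Gaussian polynomial of bounded degree is $\prec$ its mean.

\subsection{Spectral windows}

\begin{lemma}\label{lem:pert}
Let $K,K'$ be symmetric matrices with $\|K\|\le R^C\eta$, and let $\Lambda=|K|+\eta$, $\Lambda'=|K'|+\eta$. If $\|\Lambda^{-1/2}(K'-K)\Lambda^{-1/2}\|\le s\le1/4$, then
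$$
|\lambda_j(K')-\lambda_j(K)|\le s(|\lambda_j(K)|+\eta),\qquad\tfrac12\le\frac{\Tr\Lambda'^{-1}}{\Tr\Lambda^{-1}}\le2,\qquad\Lambda'^{-1}\le C(\log R)\Lambda^{-1}.
$$
\end{lemma}

\begin{proof}
The first two statements follow from $K-s\Lambda\le K'\le K+s\Lambda$ and the min-max principle. For $y\ge\eta$, a Neumann series gives $\|\Lambda^{1/2}(K'-iy)^{-1}\Lambda^{1/2}\|\le C$. The third statement follows, since $\Lambda'^{-1}\le C\sum\Im(K'-iy)^{-1}$, summed over $y=2^k\eta\le2\|\Lambda'\|$.
\end{proof}

\begin{lemma}\label{lem:schur}
Let $K$ be a deterministic symmetric matrix of polynomial norm and dimension. Put $\Lambda=|K|+1$, and suppose $w\ge\max(1,\Tr\Lambda^{-1})$. Let $Y$ be a centred Gaussian symmetric matrix with $\|\EE Y\Lambda^{-1}Y\|\le s^2$, where $R^{-C}\le s\le1/B$. Then $\|\Lambda^{-1/2}Y\Lambda^{-1/2}\|\prec s$.

If $m\ge B^2w$ and $P=1_{[-m,m]}(K)$, the spectrum of $K+Y$ agrees on $[-3,3]$ with that of
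$$
K_P=P\big(K+Y-\EE[Y(1-P)K^{-1}Y]\big)P\quad\text{on the range of }P,
$$
to within an error $\prec(w/m)^{1/2}$.
\end{lemma}

\begin{proof}
Write $\hat Y=\Lambda^{-1/2}Y\Lambda^{-1/2}=\sum g_iC_i$, so that $\sum C_i^2\le s^2\Lambda^{-1}$. By \eqref{eq:Kh}, $\|\hat Y\|\prec s$ and $\|(1-P)\hat Y(1-P)\|\prec m^{-1/2}$. So for $|\lambda|\le4$ the compression of $K+Y-\lambda$ to the range of $1-P$ is invertible, with constant signature. Its inverse is $\Lambda^{-1/2}(J+J_1)\Lambda^{-1/2}$, where $J=(1-P)\Lambda K^{-1}$ and $\|J_1\|\prec m^{-1/2}$. Moreover
$$
\EE\|\hat YJ\hat Y-\EE\hat YJ\hat Y\|_{\HS}^2\le2\sum_{i,j}\|C_iJC_j\|_{\HS}^2\le2\Tr(\Lambda^{-1}J\Lambda^{-1}J)\lesssim w/m.
$$
By hypercontractivity, the Schur complement of $K+Y-\lambda$ on the range of $P$ is $K_P-\lambda+\Lambda^{1/2}J_2\Lambda^{1/2}$, with $\|J_2\|\prec(w/m)^{1/2}$. Lemma \ref{lem:pert} gives $P\Lambda\le C(\log R)(|K_P|+1)$. So the Schur complement lies between the two matrices $K_P-\lambda\pm s'(|K_P|+1)$, with $s'\prec(w/m)^{1/2}$. Counting negative eigenvalues for each $|\lambda|\le4$ proves the lemma.
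\end{proof}

The input from Dyson Brownian motion is the following statement, which is deduced from \cite{HL,LY} in Appendix \ref{app:goe}. The variance of a GOE matrix means that of an off-diagonal entry.

\begin{lemma}\label{lem:goe}
Let $D'$ be a deterministic symmetric matrix of dimension at most $n^6$, with $\|D'\|\le n^5$ and $\Tr(|D'|+1)^{-1}\lesssim n$. Let $X$ be a GOE matrix of variance $n^{-1.01}+n^{-1.95}$. On an overwhelming event, every sequence which agrees with the spectrum of $D'+X$ to within $n^{-5/4}$ on $[-3/2,3/2]$ is good.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:matrix}}
To apply Lemma \ref{lem:schur}, we need that no single $g_x$ couples strongly to the eigenvectors near $z$. We arrange this by revealing the offending variables.

Let $\eta_k=2^{k_*-k}\eta$ for $0\le k\le k_*=O(\log R)$, where $\eta_0$ is a sufficiently large power of $R$. At step $k$ we have a set $\mathcal S_k$ of unrevealed sites, and the $\sigma$-algebra $\fF_k$ of the information revealed so far. Initially $\mathcal S_0$ contains every site. We shall choose $\mathcal S_{k+1}\subset\mathcal S_k$ to be $\fF_k$-measurable. Hence, given $\fF_k$, the unrevealed variables remain independent standard Gaussians. Define
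$$
K_k=\EE[H-z\,|\,\fF_k],\qquad\Lambda_k=|K_k|+\eta_k,\qquad I_x^k=\EE\big[\|Z_x\Lambda_k^{-1/2}\|_{\HS}^2\,\big|\,\fF_k\big].
$$
We continue as long as
\begin{equation}\label{eq:inv}
\Tr\Lambda_k^{-1}\le8C_0n/\eta\qquad\text{and}\qquad I_x^k\le B^2n/\eta\quad\text{for all }x\in\mathcal S_k.
\end{equation}
Both conditions hold for $k=0$, by the choice of $\eta_0$.

Suppose that they hold at step $k$. Pisier's inequality \cite{P86} bounds each $L^p$ norm of $F-\EE F$, for a normed space valued function $F(g)$, by $\pi/2$ times that of $\sum g_x'\partial F/\partial g_x$, where $g'$ is an independent copy of $g$. Apply it in the unrevealed variables to $F=\Lambda_k^{-1/2}H\Lambda_k^{-1/2}$. By domination and hypercontractivity,
\begin{equation}\label{eq:variance}
\Big\|\sum_{x\in\mathcal S_k}\Big(\frac{\partial F}{\partial g_x}\Big)^2\Big\|\le\frac{4\tau}{\eta_k}\max_{x\in\mathcal S_k}\|Z_x\Lambda_k^{-1/2}\|^2\,\|\av Z_x^*Z_x\|\prec B^{-4}.
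\end{equation}
So \eqref{eq:Kh} gives
\begin{equation}\label{eq:stable}
\|\Lambda_k^{-1/2}(H-z-K_k)\Lambda_k^{-1/2}\|\prec B^{-2}.
\end{equation}

Now reveal $g_x$ for every $x\in\mathcal S_k$ with $I_x^k>Bn/\eta$. Since $\av I_x^k\prec\Tr\Lambda_k^{-1}$, this removes a fraction $\prec1/B$ of the sites. By taking a conditional expectation, we see that \eqref{eq:stable} also holds with $K_{k+1}$ in place of $H-z$. Lemma \ref{lem:pert} and hypercontractivity then give, for $x\in\mathcal S_{k+1}$,
$$
I_x^{k+1}\prec\EE\big[\|Z_x\Lambda_k^{-1/2}\|_{\HS}^2\,\big|\,\fF_{k+1}\big]\prec I_x^k\le Bn/\eta.
$$
So the second condition in \eqref{eq:inv} persists on an overwhelming event. Lemma \ref{lem:pert} also gives
$$
\Tr\Lambda_{k+1}^{-1}\le4\Tr\Lambda_k^{-1}\le8\Tr(|H-z|+\eta)^{-1}.
$$
So if the first condition fails, we are in the first alternative of the proposition.

We may therefore condition on $\fF_{k_*}$, and assume that \eqref{eq:inv} holds for $k=k_*$ and that only $o(M)$ sites have been revealed. Write
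$$
\frac{H-z}\eta=K+Y+Y',\qquad K=\frac{K_{k_*}}\eta,\qquad Y=\frac{(\tau/M)^{1/2}}\eta\sum_{x\in\mathcal S_{k_*}}g_xA_x,\qquad\Lambda=|K|+1.
$$
The remainder $Y'$ comes from $H_2$. The proof of \eqref{eq:stable}, with the extra factor $n^{-10}$, gives $\|\Lambda^{-1/2}Y'\Lambda^{-1/2}\|\prec n^{-10}$. The $A_x$ are dominated by the maps $\EE[Z_x^*Z_x|\fF_{k_*}]^{1/2}$, so $\|\EE Y\Lambda^{-1}Y\|\prec B^{-4}$, as in \eqref{eq:variance}. By Lemma \ref{lem:pert}, applied first to $K$ and then to $K+Y$, the term $Y'$ moves the eigenvalues in $[-3,3]$ by at most $n^{-9}$.

Apply Lemma \ref{lem:schur} with $w\asymp n$ and $m=n^4$. It replaces $K+Y$ by $K_P$, with error $\prec n^{-3/2}$. The rank of $P$ is $O(n^5)$. On its range $\|(D-z)f\|\le\theta\|f\|$, because $\|K_{k_*}-(D-z)\|\prec R^{-1/4}$. Nondegeneracy therefore shows that, for every symmetric $A$ on the range of $P$,
$$
\Var\Tr AY=\frac\tau{M\eta^2}\sum_{x\in\mathcal S_{k_*}}(\Tr AA_x)^2\ge\frac{\|A\|_{\HS}^2}{3nB^8}\ge4n^{-1.01}\|A\|_{\HS}^2.
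$$
The right side exceeds $\Var\Tr AX$, for $X$ as in Lemma \ref{lem:goe}. On a larger probability space we may thus write $PYP=X+Y''$, with $Y''$ Gaussian and independent of $X$. The covariance of $Y''$ is at most that of $PYP$. By Lemmas \ref{lem:schur} and \ref{lem:pert}, the matrix $D'=K_P-X$ satisfies the hypotheses of Lemma \ref{lem:goe} on an overwhelming event. It is independent of $X$. The errors made so far, together with $n^{-4/3}$, total less than $n^{-5/4}$. So Lemma \ref{lem:goe} proves the proposition.\qed

\section{The density of phase shifts}\label{sec:density}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Suppose that two unitary operators differ by an operator of rank $o(N)$ plus one of norm $o(1)$. The min-max principle for $|S-e^{2iz}|$ shows that the number of eigenvalues of either in an arc is at most $o(N)$ plus the number for the other in a slightly larger arc. Since $\mu$ has no atoms, it suffices to connect $S$, by such changes, to a scattering matrix for which \eqref{eq:GH} is known.

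Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\rho=R^{1-\eps}$, take a large constant $C_1$, and put
$$
V^{(1)}=V^{(2)}+W_\rho,\qquad V^{(2)}=\chi(r/\rho)V_0,\qquad V^{(3)}=\chi(hr/C_1)V_0.
$$
In the original units, $V^{(3)}$ is independent of $h$ and equals $V_0$ near infinity. So it satisfies \eqref{eq:GH} with the same $\mu$.

In those units $V^{(2)}$ and $V^{(3)}$ are uniformly bounded symbols, and $|V^{(i)}|+|x\cdot\nabla V^{(i)}|$ is small. The semiclassical Mourre estimate, with the generator of dilations as conjugate operator, gives the usual bound $C/h$ for their resolvents between the weights $\la x\ra^{\pm(1/2+\iota)}$; see \cite{RT}. In our units, it follows that $r^{-1/2-\iota}\cR^{(2)}r^{-1/2-\iota}$ is uniformly bounded on $L^2(r\ge\rho)$. By \eqref{eq:sup}, the operator
$$
(1+\cR_0V^{(2)})^{-1}=1-\cR_0V^{(2)}+\cR_0V^{(2)}\cR^{(2)}V^{(2)}
$$
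has norm at most $R^{C\eps}$ on $X$. By \eqref{eq:sup} and \eqref{eq:FWF}, $\|W_\rho u\|_*\prec R^{-\sigma/4+C\eps}\|u\|_X$. A Neumann series and \eqref{eq:S} now give $\|S^{(1)}-S^{(2)}\|=o(1)$.

The potentials $V$ and $V^{(1)}$ agree for $r\ge3\rho$. By Green's formula,
$$
S-S^{(1)}=-2i(\Psi^{(1)})^t(V-V^{(1)})\Psi
$$
is a pairing of the Cauchy data of $\Psi^{(1)}$ and $\Psi$ on the sphere $r=4\rho$. Both operators are polynomially bounded near this sphere, by the preceding paragraph and Lemma \ref{lem:wegner}. All derivatives of the potentials are bounded there, because $\ell\ge1$. By elliptic regularity, $k$ angular derivatives therefore cost only $C_k\rho^k$. So the harmonics of order greater than $R^{1-\eps/2}$ contribute $O(R^{-\infty})$ to the pairing. The remaining harmonics give an operator of rank $o(N)$. The same argument applies to $S^{(2)}-S^{(3)}$.
\end{proof}

\appendix

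\section{A bound for the resolvent}\label{app:res}

\begin{proof}[Proof of Lemma \ref{lem:wegner}]
We use spectral averaging, as in \cite{AENSS}. The function $\phi=\int\la y\ra^{-d}\psi_y\,dy$ is short range, and $\phi\ge R^{-C}\la x\ra^{-C}$. We can write $V=V^\natural+s\phi$, where $s$ is a Gaussian variable of fixed positive variance, independent of $V^\natural$.

Let $K=\phi^{1/2}\cR^\natural\phi^{1/2}$. Then $\Im K\ge0$ and $\phi^{1/2}\cR\phi^{1/2}=K(1+sK)^{-1}$. For $f\in L^2$, the function $\la f,K(1+sK)^{-1}f\ra$ is analytic in $\Im s<0$, has nonnegative imaginary part there, and is bounded by $\|f\|^2/|\Im s|$. Up to sign, it is thus the Stieltjes transform of a positive measure of mass at most $\|f\|^2$. By the weak $L^1$ inequality, its modulus exceeds $\lambda$ with probability at most $C\|f\|^2/\lambda$.

Apply this to $f=\phi^{-1/2}(e_k\pm e_l)$, where $e_1,e_2,\dots$ are the Hermite functions in order of degree. We find that, with probability $1-O(R^{-A})$,
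$$
|\la e_k,\cR e_l\ra|\le R^{A+C}(kl)^C\quad\text{for all }k,l.
$$
So for some fixed $m$, $\cR$ maps $H^m_{\rm comp}$ to $H^{-m}$ on the ball $r\le2R^2$, with polynomial norm. On an overwhelming event, the derivatives of $V$ up to any fixed order are polynomially bounded on this ball. Interior elliptic estimates then improve the target space to $L^2(r\le R^2)$. By symmetry, $\cR$ maps $L^2(r\le R^2)$ to $H^{-m}$, and a second use of the elliptic estimates proves the lemma.
\end{proof}

\section{GOE perturbations of an arbitrary matrix}\label{app:goe}

We use two theorems. Let $D_0$ be a deterministic symmetric $m\times m$ matrix of norm at most $1$, and add to it a GOE matrix of variance $T/m$. Let $\gamma_i$ be the $i/m$ quantile of the free convolution of the spectral measure of $D_0$ with the semicircle law of variance $T$.

\begin{itemize}
\item[(HL)] If $T\le(\log m)^{-2}$, then with probability $1-O(m^{-\infty})$ the $i$th eigenvalue lies between $\gamma_{i-k}$ and $\gamma_{i+k}$ for every $i$, up to an error $O(m^{-\infty})$. Here $k=(\log m)^C$. This is \cite[Corollary 3.2]{HL}.
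\item[(LY)] Suppose that $m^{-1}\Im\Tr(D_0-x-iy)^{-1}\asymp1$ for $|x|\le G$ and $\ell\le y\le10$, where $\ell\ge1/m$, $G\le m^{-c}$ and $m^c\ell\le T\le m^{-c}G$. Let $|\gamma_i|<G/2$. Then any fixed number of consecutive gaps starting at index $i$, multiplied by a deterministic factor comparable to $m$, have asymptotically the same law as the normalized GOE gaps at that index. This is \cite[Theorem 2.5 and Lemma 3.2]{LY}. For bulk indices, that law converges to the limiting gap law \cite{EY}.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem:goe}]
We may assume that the dimension exceeds $n^{0.99}$. Let $s=n^{-0.01}$, and write $X=X_1+X_2$, with independent summands of variances $\tau_1=s/n$ and $\tau_2=n^{-1.95}$. The first summand regularizes the density, and the second produces the spacing law.

By (HL), applied to $n^{-5}(D'+X_1)$, the number of eigenvalues of $D'+X_1$ in any subinterval of $[-3,3]$ is $n\int p+O(\log^Cn)$. Here $np$ is the density of the unnormalized free convolution. Also $\Tr(|D'+X_1|+1)^{-1}\lesssim n$, by Lemmas \ref{lem:schur} and \ref{lem:pert}.

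We estimate $p$ by a local version of an argument of Biane \cite{Bi}. Let $d_i$ be the eigenvalues of $D'$, and put $F(\omega)=\sum(d_i-\omega)^{-1}$. The density is continuous. Where $p(x)>0$, the subordination function $\omega=\omega(x)$ satisfies
$$
\omega=x+\tau_1F(\omega),\qquad\Im\omega=\pi sp(x),\qquad\tau_1\sum|d_i-\omega|^{-2}=1.
$$
Let $|x|\le3$. The terms with $|d_i|\ge2|\omega|+1$ contribute $O(s)$ to $\tau_1F(\omega)$. There are $O(n(1+|\omega|))$ other terms, and by the Cauchy--Schwarz inequality they contribute $O(s^{1/2}(1+|\omega|)^{1/2})$. Hence $|\omega-x|\lesssim s^{1/2}$, and $p\lesssim s^{-1/2}$.

The terms with $|d_i|>10$ contribute $O(s)$ to the third identity. Applying the Cauchy--Schwarz inequality to the remaining $O(n)$ terms gives $\tau_1\sum|d_i-\omega|^{-4}\gtrsim1/s$. Therefore
$$
\Re(1-\tau_1F'(\omega))=2\tau_1(\Im\omega)^2\sum|d_i-\omega|^{-4}\gtrsim sp^2.
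$$
As $\omega'=(1-\tau_1F'(\omega))^{-1}$, the function $p^3$ has Lipschitz constant $O(s^{-2})$ on $[-3,3]$.

Divide $[0,1)$ into intervals of length $\eta'\asymp n^{-0.9}$, and group the indices into blocks according to the interval containing $\lambda_j(D'+X_1)$. For $x_0\in[-1,2]$, apply Lemma \ref{lem:schur} with
$$
K=(D'+X_1-x_0)/\eta',\qquad Y=X_2/\eta',\qquad m=n^{1/2}.
$$
Here $w\prec n^{0.105}$ and $\|\EE Y\Lambda^{-1}Y\|\prec n^{-0.045}$. In particular, $X_2$ moves the eigenvalues in $[-1,2]$ by $o(\eta')$. So the indices counted in the definition of a good sequence differ from the union of the blocks by $O(n^{0.11})$. The intervals on which $p\le s$ contain $O(n^{0.99})$ indices in all, and we discard them.

In any other interval choose $x_0$ with $p(x_0)\ge s$, and put $\rho_0=np(x_0)$, so that $n^{0.99}\le\rho_0\lesssim n^{1.005}$. On the window $|x-x_0|\le m\eta'\asymp n^{-0.4}$, the density $np$ equals $\rho_0(1+o(1))$. For a GOE matrix, the correction term in $K_P$ is a scalar. Lemma \ref{lem:schur} thus identifies the gaps in our block with those of $P(D'+X_1)P+PX_2P$, with an error at most $n^{-1.09}=o(1/\rho_0)$.

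This last matrix has dimension $m'\asymp\rho_0n^{-0.4}$. Rescale the window to $[-1,1]$. The spectrum of $P(D'+X_1)P$ is then uniformly distributed down to the scale $\ell=m'^{-0.99}$, and the time $T\asymp m'\tau_2n^{0.8}$ lies between $m'^{-0.96}$ and $m'^{-0.89}$. So, conditionally on $X_1$, (LY) applies with $G=m'^{-0.01}$ to every index of the block.

Let $b\gtrsim n^{0.09}$ be the length of the block, and let $f\in C_c^\infty((0,\infty)^{k+1})$. Consider the sum over the block of $f$, evaluated at $k+1$ consecutive normalized gaps. Its expectation is $b(\la f\ra+o(1))$. By the Hoffman--Wielandt inequality, it is a function of $X_2$ with Lipschitz constant $O(\rho_0b^{1/2})$ in the Hilbert--Schmidt norm. By Gaussian concentration, its fluctuation is $\prec\rho_0(b\tau_2)^{1/2}\lesssim n^{0.03}b^{1/2}$, which is $o(b)$. The sum also changes by only $o(b)$ if the eigenvalues are moved by $o(1/\rho_0)$. This covers every sequence allowed in the lemma.

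Finally, $O$ is a bounded continuous function of $k+1$ positive gaps, and does not depend on their normalization. Given $e'>0$, choose smooth compactly supported $\chi$ and $f$ with $0\le\chi\le1$, $\la\chi\ra\ge1-e'$ and $|O-f|\le e'+\|O\|_\infty(1-\chi)$. Applying the preceding paragraph to $f$ and $\chi$, we find that the sum of $O_j-\la O\ra$ over the block is $O(e'b)$. Taking $e'$ small and summing over the blocks proves the lemma.
\end{proof}

\end{document}
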